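\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\Se}{\mathbb{S}}
\newcommand{\DT}{\mathrm{DT}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Mut}{Mut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Symmetries of singularities and cluster modular groups}
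\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13F60, Secondary 20F36, 32S55, 53D37, 57K10}
\keywords{Plane curve singularity, quiver mutation, cluster modular group, positive braid, Grassmannian, vanishing cycle}

\begin{abstract}
We show that the mutation equivalences between the quivers of two plane curve singularities of multiplicity at least three, taken modulo the Donaldson--Thomas transformation, are in natural bijection with the isotopy classes of homeomorphisms between their links. This determines the cluster modular group of every plane curve singularity, and in particular of every Grassmannian.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper sets up a dictionary between the symmetries of plane curve singularities and the symmetries of cluster algebras. S.~Fomin, P.~Pylyavskyy, E.~Shustin and D.~Thurston~\cite{FPST} attached a quiver, and hence a cluster algebra, to each real morsification of a plane curve singularity. They conjectured that the mutation class of this quiver is a complete invariant of the topological type \cite[Conjecture~5.5]{FPST}. They also asked for an intrinsic explanation of this correspondence, singling out the fact that $x^a+y^b=0$ receives the cluster structure of the Grassmannian $\Gr_{a,a+b}$.

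The conjecture predicts \emph{when} a mutation equivalence exists. An intrinsic correspondence should also say \emph{what} the mutation equivalences are. Our main result, Theorem~\ref{th:main}, does this. Every sequence of mutations between the quivers of two singularities of multiplicity at least~$3$ defines a homeomorphism of $S^3$ matching their links. Every such homeomorphism that preserves orientations arises in this way. Its isotopy class determines the isomorphism of cluster algebras up to a power of the Donaldson--Thomas transformation~$\DT$. For a single singularity with quiver $Q$ and link~$L$, we obtain
\[
\Gamma(Q)/\langle\DT\rangle\;\cong\;\Sym(L),
\]
where $\Gamma(Q)$ is the cluster modular group and $\Sym(L)$ is the symmetry group of the oriented link. Here the quiver of a singularity is read off from its braid; see Remark~\ref{rem:morsifications} for the relation with morsifications.

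Cluster modular groups are known for acyclic quivers~\cite{ASS} and for triangulated surfaces~\cite{BS}. For other quivers, the difficulty is to bound the group from above, since an arbitrary sequence of mutations passes through quivers with no visible geometric meaning. For Grassmannians, C.~Fraser~\cite{Fr} constructed an action of an extended affine braid group, and conjectured that it accounts for the whole modular group together with the twist and the evident symmetries. He computed the group for $\Gr_{3,9}$ and $\Gr_{4,8}$. To our knowledge, no Grassmannian of infinite mutation type had been treated. Corollary~\ref{cor:grassmannian} computes the group in all cases, and the answer has the predicted shape. (We describe the generators by braid moves, and do not compare them with Fraser's formulas.) For instance, if $a,b\ge3$ are coprime, then the cluster modular group of $\Gr_{a,a+b}$ is cyclic of order $2(a+b)$.

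The closest earlier result on singularities is due to R.~Casals~\cite{Ca}. He proved that the mutation class of a malleable divide determines the integral monodromy module, and hence the topological type in the irreducible case. Cluster automorphisms have been constructed from isotopies of links in \cite{CG1,Hu}. Theorem~\ref{th:main} is a converse to such constructions.

The proof avoids the intermediate quivers altogether. Using the work of C.~Amiot and S.~Oppermann~\cite{AO}, we turn a mutation equivalence into an equivalence of derived categories. These are directed Fukaya categories of Milnor fibers in the sense of P.~Seidel~\cite{Se1}, and the classification theorem of F.~Haiden, L.~Katzarkov and M.~Kontsevich~\cite{HKK} assigns a simple closed curve to each exceptional object. We then show that a distinguished basis of vanishing cycles is determined up to homeomorphism by the intersection numbers in its Hurwitz orbit, and that the curves determine the objects. The idea of passing from autoequivalences to mapping classes through spherical objects appears, for closed surfaces, in~\cite{AS}. The configurations of curves that we use were studied in \cite{BLL,CG2}.

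\begin{center}\textsc{Organization of the paper}\end{center}

Sections~\ref{sec:braids} and~\ref{sec:quivers} introduce the two sides of the correspondence, and Section~\ref{sec:main} states the main theorem. Sections~\ref{sec:surfaces} and~\ref{sec:rigidity} deal with curves on fiber surfaces. Sections~\ref{sec:potentials} and~\ref{sec:curves} relate a derived category first to mutations and then to curves. The two directions of the main theorem are proved in Sections~\ref{sec:forward} and~\ref{sec:backward}. Section~\ref{sec:examples} treats Grassmannians.

\section{Singularities and braids}\label{sec:braids}

A \emph{singularity} is a singular germ $(C,z)$ of a reduced complex plane curve. Let $n$ be its multiplicity and $L\subset S^3$ its oriented link. Choose coordinates in which the line $x=0$ is not tangent to~$C$. Then $L$ is a closed braid on $n$ strands, whose axis is the link of this line. This braid can be taken positive and divisible by the full twist $\Delta^2=(\sigma_{n-1}\cdots\sigma_1)^n$; see \cite[Lemma~13.5]{FPST}.

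\begin{definition}
A \emph{word} is a word $w$ in the letters $\sigma_1,\dots,\sigma_{n-1}$ in which every letter occurs. The closure of its braid is denoted $L(w)$. A word is \emph{standard} if $n\ge3$ and it ends with $(\sigma_{n-1}\cdots\sigma_1)^n$. Thus the braid of a singularity of multiplicity at least~$3$ is given by a standard word.
\end{definition}

\begin{definition}
The \emph{moves} on words are
\begin{itemize}
\item[(M1)] $\sigma_i\sigma_j\to\sigma_j\sigma_i$ for $|i-j|\ge2$;
\item[(M2)] $\sigma_i\sigma_{i+1}\sigma_i\to\sigma_{i+1}\sigma_i\sigma_{i+1}$, and its inverse;
\item[(M3)] the cyclic shift $\sigma_iu\to u\sigma_i$ of the whole word.
\end{itemize}
\end{definition}

\begin{definition}
For oriented links $L$ and $L'$, let $\Top(L',L)$ be the set of isotopy classes of homeomorphisms $(S^3,L')\to(S^3,L)$ which preserve the orientations of the sphere and of the links. Put $\Sym(L)=\Top(L,L)$.
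\end{definition}

Each move is an isotopy of closed braids. So a sequence of moves from $w$ to $w'$ defines an element of $\Top(L(w'),L(w))$. For the links of standard words, Waldhausen's theorem~\cite{Wa} says that an element of $\Top(L',L)$ is determined by the outer isomorphism of link groups that it induces.

\section{Quivers of words}\label{sec:quivers}

\begin{definition}
A \emph{brick} in \emph{row}~$i$ of a word $w$ is a pair $(a,b)$ of positions of consecutive occurrences of~$\sigma_i$. The quiver $Q(w)$ has the bricks as vertices, and has
\begin{itemize}
\item a \emph{horizontal} arrow $(a,b)\to(b,c)$ for consecutive bricks in a row;
\item an \emph{oblique} arrow $(c,d)\to(a,b)$ for bricks in adjacent rows with $a<c<b<d$.
\end{itemize}
An arrow has \emph{degree}~$1$ if it goes from some row $i+1$ to row~$i$, and degree~$0$ otherwise. We number the bricks $1,\dots,\mu$, row by row starting with row~$1$, and from left to right in each row. The arrows of degree~$0$ are those that increase the number.
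\end{definition}

This is the quiver of the plabic fence of~$w$ \cite[Section~12]{FPST}. Unlike~\cite{FPST}, we distinguish between a quiver and its opposite.

Delete from $w$ all letters other than $\sigma_i$ and $\sigma_{i+1}$, and split what is left into $s$ maximal blocks of equal letters. For $1\le j\le s-2$, let $u_j$ be the brick joining block~$j$ to block $j+2$. The oblique arrows between rows $i$ and $i+1$ are the arrows $u_{j+1}\to u_j$. The \emph{faces} of $Q(w)$ are the oriented cycles
\[
u_j\to\cdots\to u_{j+2}\to u_{j+1}\to u_j,
\]
where the dots stand for horizontal arrows. We call $w$ \emph{dense} if $n\ge3$ and $s\ge5$ for every~$i$. Standard words are dense.

\begin{lemma}\label{lem:faces}
The faces are full subquivers, and they are exactly the oriented cycles of degree~$1$. If $w$ is dense, then attaching a disk to $Q(w)$ along each face gives a contractible complex.
\end{lemma}

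\begin{proof}
The first claim is clear. A cycle of degree~$1$ has two oblique arrows, say $u_{j+1}\to u_j$ and $u_{p+1}\to u_p$, joining the same two rows in opposite directions. Horizontal arrows point to the right, so $j\le p+1$ and $p\le j+1$. Hence $p=j\pm1$, and the cycle is a face. The faces between two adjacent rows form a disk which meets each of these rows in a connected set. This gives the last claim.
\end{proof}

\begin{definition}
A \emph{mutation equivalence} from $Q'$ to $Q$ is a seed of the cluster algebra of~$Q$ (with trivial coefficients), together with an isomorphism of $Q'$ onto the quiver of this seed. It induces an isomorphism of cluster algebras, so mutation equivalences can be composed. Their set is denoted $\Mut(Q',Q)$. The \emph{cluster modular group} is $\Gamma(Q)=\Mut(Q,Q)$.
\end{definition}

The quiver $Q(w)$ has a maximal green sequence~\cite{SW}. This sequence defines the \emph{Donaldson--Thomas transformation} $\DT\in\Gamma(Q(w))$, which commutes with all mutation equivalences~\cite{KD}.

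A sequence of moves from $w$ to $w'$ defines an element of $\Mut(Q(w'),Q(w))$, as follows; see the proofs of \cite[Propositions 12.7 and~13.11]{FPST}. The move (M1) does not change the quiver. The move (M2) is the mutation at the brick $k$ formed by the two letters~$\sigma_i$, which then passes to row $i+1$. The move (M3) is the sequence of mutations at the bricks of row~$i$, from left to right. At each of these last mutations, the arrows leaving the mutated vertex go to its neighbors in the row, and the arrows entering it come from adjacent rows.

\section{Main theorem}\label{sec:main}

\begin{theorem}\label{th:main}
Let $w$ and $w'$ be standard words of two singularities of multiplicity at least~$3$, with links $L$ and~$L'$. There is a bijection
\[
\Theta\colon \Mut(Q(w'),Q(w))/\langle\DT\rangle\longrightarrow\Top(L',L)
\]
which is compatible with composition. It takes the mutation equivalence defined by any sequence of moves to the homeomorphism defined by the same sequence. In particular, $\Gamma(Q(w))/\langle\DT\rangle\cong\Sym(L)$.
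\end{theorem}

One half of this statement does not require the links to be algebraic.

\begin{theorem}\label{th:injection}
For any standard words $w$ and $w'$, there is an injection
\[
\Theta\colon\Mut(Q(w'),Q(w))/\langle\DT\rangle\longrightarrow\Top(L(w'),L(w)).
\]
\end{theorem}

Thus, among positive braids containing a full twist, on at least three strands, the mutation class determines the link. If the link is hyperbolic, then $\langle\DT\rangle$ has finite index in the cluster modular group.

\begin{remark}\label{rem:morsifications}
Let $D$ be a divide of the singularity. Then $Q(D)$ is mutation equivalent to $Q(w)$ whenever triangle moves turn $D$ into a scannable divide whose braid is positive-isotopic to~$w$ \cite[Sections 12--14]{FPST}. This covers the morsifications discussed in \cite[Remark~13.8]{FPST}, including the Lissajous divides. We make no claim about other divides.
\end{remark}

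\begin{remark}
Multiplicity~$2$ has to be excluded. These are the singularities $A_\mu$, whose cluster modular groups are generated by $\DT$~\cite{ASS}. But for odd $\mu$ the link has a symmetry exchanging its two components.
\end{remark}

\section{Fiber surfaces}\label{sec:surfaces}

\begin{definition}
Let $\Sigma(w)$ be the usual Seifert surface of the closed braid. It consists of $n$ stacked disks and, for each occurrence of~$\sigma_i$, a band joining disks $i$ and $i+1$. For two bands $a,b$ in the same row, let $[a,b]$ be the simple closed curve which goes up through~$a$ and comes back through~$b$. For a brick $v=(a,b)$ put $V_v=[a,b]$, and let $\bV(w)=(V_1,\dots,V_\mu)$.
\end{definition}

We recall the properties of these curves; see \cite{BLL,CG2}. They form a basis of $H_1(\Sigma(w))$. Draw them with straight chords in the disks, letting consecutive curves of a row cross in their common band. Then $V_u$ and $V_v$ meet once if $u$ and $v$ are joined by an arrow, and are disjoint otherwise. Each face of $Q(w)$ corresponds to a component of the complement of the curves, which we call a \emph{polygon}. Its corners are the arrows of the face, and its sides are coherently oriented. No two polygons share a side, and all other components of the complement meet $\partial\Sigma(w)$. All this can be seen in the disk shared by two adjacent rows.

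Write $\tau_V$ for the right-handed Dehn twist along~$V$, and $\tau_v=\tau_{V_v}$. All arrows give intersection points of the same sign. So we can orient $\Sigma(w)$ in such a way that
\begin{equation}\label{eq:resolution}
\text{for each arrow $u\to v$, the curve $\tau_u(V_v)$ is the oriented resolution of $V_u\cup V_v$.}
\end{equation}
Then $\tau_{[a,b]}[b,c]=[a,c]$ for any three cyclically ordered bands $a,b,c$ in a row.

The surface $\Sigma(w)$ is a fiber surface, obtained by plumbing Hopf bands with cores $V_1,\dots,V_\mu$ \cite{St,BLL}. Stacking the disks in the opposite direction only conjugates the braid by~$\Delta$. We fix the direction for which
\[
\varphi=\tau_1\tau_2\cdots\tau_\mu
\]
is the monodromy (or its inverse, depending on sign conventions that will not matter). From now on, homeomorphisms and embeddings of surfaces preserve orientation. Isotopies need not fix the boundary unless we say so.

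\begin{lemma}\label{lem:embedding}
An embedding of connected compact surfaces with nonempty boundary which is an isomorphism on $H_1$ is isotopic to a homeomorphism. If $w$ is dense, then $\Sigma(w)$ is a regular neighborhood of the union $K(w)$ of the curves and the polygons.
\end{lemma}

\begin{proof}
Push the image into the interior. No component of its complement is a disk, by injectivity on~$H_1$. By the Euler characteristic, all components are annuli. By surjectivity, they are collars of the boundary. Next, $K(w)$ is connected and has Euler characteristic $1-\mu$ by Lemma~\ref{lem:faces}. So $H_1(K(w))$ is free of rank~$\mu$. It maps onto $H_1(\Sigma(w))$, and the first claim applies.
\end{proof}

\begin{lemma}\label{lem:openbook}
Let $w,w'$ be standard words with monodromies $\varphi,\varphi'$. A homeomorphism $h\colon\Sigma(w')\to\Sigma(w)$ such that $h\varphi'h^{-1}$ is isotopic to $\varphi$ relative to the boundary defines a class $[h]\in\Top(L(w'),L(w))$. We have $[h_1]=[h_2]$ if and only if $h_2$ is isotopic to $\varphi^mh_1$ for some $m\in\ZZ$.
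\end{lemma}

\begin{proof}
Such an $h$ extends to a homeomorphism of open books. The link group is $\pi_1(\Sigma)\rtimes\ZZ$, and $\pi_1(\Sigma)$ has trivial center. So an isomorphism of link groups that respects the projections to $\ZZ$ is determined by its restriction to the group of the fiber. Inner automorphisms of the link group induce exactly the outer automorphisms $\varphi^m$ of $\pi_1(\Sigma)$. It remains to use Waldhausen's theorem, and the fact that homotopic homeomorphisms of $\Sigma$ are isotopic.
\end{proof}

\begin{definition}
A \emph{tuple} is a sequence of isotopy classes of unoriented simple closed curves in a compact oriented surface, with linearly independent homology classes. The braid group acts on tuples by the \emph{Hurwitz moves} $(V,V')\mapsto(\tau_VV',V)$ on adjacent entries. These moves preserve the product of the twists. To \emph{slide} a curve means to move it to the right by a sequence of Hurwitz moves.
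\end{definition}

\begin{lemma}\label{lem:moves}
Each move $w\to w'$ is realized by an isotopy of Seifert surfaces. The resulting homeomorphism $h\colon\Sigma(w')\to\Sigma(w)$ takes $\bV(w')$ to the tuple obtained from $\bV(w)$ by one slide for each of the mutations listed at the end of Section~\ref{sec:quivers}. The curve that slides belongs to the mutated vertex~$k$. Among the curves that it passes, those that it meets belong exactly to the heads of the arrows leaving~$k$, and it meets each of them once.
\end{lemma}

Here and below, the inverse of (M2) is obtained by reversing the construction.

\begin{proof}
For (M1) there is nothing to prove.

The move (M3) is a rotation about the axis. Label the bands of row $i$ by $0,\dots,m$. The curves of this row are $[0,1],\dots,[m-1,m]$ before the move, and $[1,2],\dots,[m-1,m],[m,0]$ after it. The other curves do not change. For $k=1,\dots,m$ in turn, slide $[0,k]$ past $[0,k-1]$ and $[k,k+1]$, omitting the former if $k=1$ and the latter if $k=m$. This turns these two curves into $[k-1,k]$ and $[0,k+1]$, and leads to the required tuple.

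For (M2), call the three bands $x_1,y,x_2$ before the move and $y_1,x,y_2$ after it. Together with the three disks they form an annulus with core~$V_k$. The move is realized by sliding one band over the other two, which is an isotopy supported near this annulus. Hence $h=\tau_k^mh_0$, where $m$ does not depend on the rest of the word, and $h_0$ acts on the upward cores of the bands by
\[
x\mapsto x_1,\qquad y_1\mapsto x_1^{-1}x_2y,\qquad y_2\mapsto y.
\]
The arrows leaving $k$ go to the brick beginning at $x_2$ and to the brick ending at~$y$, if these exist. By the formulas above and~\eqref{eq:resolution}, the tuple $h_0(\bV(w'))$ is obtained by applying $\tau_k$ to these two curves and placing $V_k$ at its new position in row $i+1$. This is the required slide. In particular $h_0$ conjugates the monodromies, as does~$h$. So $\tau_k^m$ commutes with~$\varphi$. Now choose the rest of the word so that its closure is a knot. Then $\pm1$ are not eigenvalues of $\varphi$ on homology, which forces $m=0$.
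\end{proof}

\section{Rigidity}\label{sec:rigidity}

\begin{definition}
Two tuples of length $\mu$ are \emph{similar} if, after the action of any braid on $\mu$ strands, they have the same matrix of geometric intersection numbers. A word $w$ is \emph{rigid} if every tuple similar to $\bV(w)$, in any compact oriented surface, is the image of $\bV(w)$ under an embedding of $\Sigma(w)$.
\end{definition}

Corresponding subsequences of similar tuples are similar, since a curve can be moved to the end by Hurwitz moves which change no other curve. By Lemma~\ref{lem:moves}, rigidity is invariant under moves.

\begin{lemma}\label{lem:doubling}
If a dense word $w$ is rigid and ends with $\sigma_i$, then $w\sigma_i$ is rigid.
\end{lemma}

\begin{proof}
Let $v$ be the last brick of $w$ in row~$i$. The tuple $\bV(w\sigma_i)$ consists of $\bV(w)$ and one more curve, which meets $V_v$ once and misses the others. Take a similar tuple in a surface~$S$. As $w$ is rigid, we may assume that $\Sigma(w)\subset S$, and that the tuple consists of $\bV(w)$ and a curve~$U$. Put $U$ in minimal position with respect to all curves of $\bV(w)$ \cite[Lemma~3.3]{FM}. Then $U$ meets their union at a single point $p\in V_v$. This point is not on a side of a polygon, since $U$ would have no way to leave the polygon.

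The curve $V_v$ meets at most three curves of $\bV(w)$: its predecessor in row~$i$, and one curve in each adjacent row. Suppose that it meets a curve in an adjacent row. In the notation of Section~\ref{sec:quivers}, we then have $v=u_{s-2}$, and the other brick is $u_{s-3}$. Since $s\ge5$, there is a face through $u_{s-4}$, $u_{s-3}$ and~$v$. So the segment of $V_v$ between this intersection point and the intersection with the predecessor is a side of a polygon. Hence the only segment of $V_v$ which is not a side of a polygon is the one passing through the last band, and $p$ lies on it.

By Lemma~\ref{lem:embedding}, a regular neighborhood of $K(w)\cup U$ is therefore obtained from $\Sigma(w)$ by plumbing an annulus with core $U$ across the last band. This is $\Sigma(w\sigma_i)$ with its tuple.
\end{proof}

\begin{theorem}\label{th:rigid}
Every word with $n\ge3$ whose braid is divisible by $\Delta^2$ is rigid.
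\end{theorem}

\begin{proof}
We first show that for a given $n$ it is enough to treat $\Delta^2$ itself. Suppose that the words for $\Delta^2\gamma$ are rigid, with $\gamma$ positive. Write this braid as $\gamma\Delta\Delta$, choosing for the last factor a word that ends with a given letter~$\sigma_i$. In any word for~$\Delta$, the letters $\sigma_j,\sigma_{j+1}$ form at least three blocks, because the first and the last strand must both cross both rows, in opposite directions. So our word is dense. By Lemma~\ref{lem:doubling}, the words for $\Delta^2\gamma\sigma_i$ are rigid.

Now we use induction on~$n$, writing $\Delta_n$ for the half twist on $n$ strands. For $n=3$, take the word $\sigma_1^2\sigma_2\sigma_1^2\sigma_2$. Its tuple is a \emph{star}: three disjoint curves, each crossing a fourth curve once. The surface is a regular neighborhood of the star. Regular neighborhoods of any two labeled stars are homeomorphic, since the central curves can be oriented so that the cyclic orders of the three crossings agree. So this word is rigid.

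Let $n\ge4$, and write $\Delta_{n-1}^2$ as a standard word. The word
\[
w=\sigma_2\cdots\sigma_{n-1}\,\Delta_{n-1}^2\,\sigma_{n-1}\cdots\sigma_1
\]
is dense. Cyclic shifts and braid relations turn it into $\Delta_{n-1}^2\,\sigma_1\cdots\sigma_{n-2}\sigma_{n-1}\sigma_{n-2}\cdots\sigma_1$. Deleting the single letter $\sigma_{n-1}$ changes neither the surface nor the tuple, so $w$ is rigid by induction. By Lemma~\ref{lem:doubling}, so is $w\sigma_1$, which is a cyclic shift of a word for~$\Delta_n^2$.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $w$ be standard. A homeomorphism of $\Sigma(w)$ which fixes each curve of $\bV(w)$ up to isotopy is isotopic to the identity.
\end{lemma}

\begin{proof}
The curves fill the surface by Lemma~\ref{lem:embedding}. So the mapping class has finite order, and is represented by an isometry of a hyperbolic metric~\cite{FM}. It fixes every curve of every tuple in the Hurwitz orbit of $\bV(w)$. By the proof of Theorem~\ref{th:rigid}, one of these tuples contains a star. The isometry fixes three distinct points on the central geodesic of the star. Hence it fixes this geodesic pointwise, and is the identity.
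\end{proof}

\section{Potentials and derived categories}\label{sec:potentials}

Fix a standard word $w$, and let $Q=Q(w)$. We work over~$\CC$. Let $W$ be the sum of the faces of~$Q$, viewed as a potential. By Lemma~\ref{lem:faces}, any combination of all the faces with nonzero coefficients can be turned into $W$ by rescaling the arrows. The Jacobian algebra of $(Q,W)$ is graded. Its part of degree~$0$ is the algebra $\Lambda=\Lambda(w)$ given by the arrows of degree~$0$, with one relation $\partial_\rho W$ for each arrow $\rho$ of degree~$1$. Let $\widetilde\Lambda$ be the dg path algebra with the same arrows and, for each~$\rho$, a generator in cohomological degree $-1$ whose differential is $\partial_\rho W$.

Recall from~\cite{DWZ} that a potential is \emph{rigid} if every oriented cycle is cyclically equivalent to an element of the Jacobian ideal. This property is preserved by mutations and by restriction to full subquivers, and it excludes oriented $2$-cycles. The rigidity of $W$ is also proved in~\cite{CG2}.

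\begin{lemma}\label{lem:potential}
The potential $W$ is rigid, and its Jacobian algebra is finite-dimensional. The map $\widetilde\Lambda\to\Lambda$ is a quasi-isomorphism. Hence $\Lambda$ has global dimension at most~$2$, with minimal relations $\partial_\rho W$.
\end{lemma}

\begin{proof}
A \emph{hook} is a path $u_{j+1}\to u_j\to\cdots\to u_{j+2}$. Differentiate $W$ with respect to the arrow $u_{j+2}\to u_{j+1}$. This shows that the hook equals, up to sign, the path $u_{j+1}\to\cdots\to u_{j+3}\to u_{j+2}$, or is zero if $u_{j+3}$ does not exist. The replacement keeps the number of oblique arrows and moves one of them to the right. So every path reduces to zero or to a path without hooks. The same holds for cycles up to rotation.

In a path without hooks, the oblique arrow that follows $u_{j+1}\to u_j$ starts at a brick whose right end is smaller than that of $u_{j+1}$. Hence such paths have bounded length, and there are no such cycles. This proves the first assertion.

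Let $\rho\colon u_{j+1}\to u_j$ have degree~$1$, so that $u_j$ lies in the lower of the two rows. Since $w$ is standard, the last brick $u_{s-2}$ lies in the lower row too. Hence $u_{j+2}$ exists, and $\partial_\rho W$ contains the path $u_j\to\cdots\to u_{j+2}\to u_{j+1}$. This path is the leading term for the lexicographic order in which horizontal arrows exceed oblique ones. Each leading term consists of horizontal arrows followed by one oblique arrow, which determines it. So leading terms cannot overlap. In the associated graded complex of~$\widetilde\Lambda$, the summand belonging to a path is thus a tensor product of acyclic two-term complexes, one for each leading term in the path. Therefore $\widetilde\Lambda$ has cohomology only in degree~$0$.
\end{proof}

Let $\cD=\cD(w)$ be the bounded derived category of finite-dimensional representations of~$\Lambda$. Let $P_v$ and $E_v$ be the indecomposable projective and the simple representations. Let $\Se$ be the Serre functor, and put $\Se_2=\Se[-2]$. The orbit category $\cD/\Se_2$ embeds fully faithfully into the cluster category $\mathcal C$ of~$\Lambda$~\cite{Am}. By Lemma~\ref{lem:potential}, the following known results apply.

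\begin{itemize}
\item[(C1)] The seeds of $Q$ correspond bijectively to the cluster-tilting objects of $\mathcal C$ reachable from~$\Lambda$, compatibly with summands, quivers and mutations~\cite{CKLP}. The shift functor corresponds to $\DT^{\pm1}$~\cite{KD}.
\item[(C2)] Each of these objects has a \emph{lift} $T=\bigoplus T_v$ in~$\cD$, unique up to applying a power of $\Se_2$ to each summand. The graded algebra $\bigoplus_p\Hom(T,\Se_2^{-p}T)$ is the Jacobian algebra of the corresponding mutation of $(Q,W)$, for a grading of the arrows in which the potential has degree~$1$. For $T=\Lambda$ this is our grading.

Suppose that the arrows leaving $k$ have degree~$0$. Then the mutation at $k$ is lifted by replacing $T_k$ with the cocone of $\bigoplus_{k\to j}T_j\to T_k$. Degrees add under composition of arrows, the reverses of the arrows leaving $k$ get degree~$0$, and the reverse of an arrow of degree $d$ entering $k$ gets degree $1-d$. See \cite[Sections 3 and~6]{AO}.
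\item[(C3)] Let $w'$ be another standard word. If the graded algebra of a lift $T$ is isomorphic to the graded Jacobian algebra of~$w'$, matching the vertices, then there is a triangle equivalence $F\colon\cD(w')\to\cD(w)$ with $F(P'_v)\cong T_v$. This is the recognition theorem \cite[Theorem~3.5]{AO}.
\end{itemize}

\begin{proposition}\label{pr:lift}
Let $w,w'$ be standard words, and let $g\in\Mut(Q(w'),Q(w))$. Then the seed of $g$ has a lift $T$ whose graded quiver is $Q(w')$ with its own grading. This lift is unique up to a power of $\Se_2$ applied to all of~$T$. There is a triangle equivalence $F\colon\cD(w')\to\cD(w)$ with $F(P'_v)\cong T_v$.
\end{proposition}

\begin{proof}
Any lift gives a rigid potential $W''$ on $Q(w')$, homogeneous of degree~$1$ for some grading. A face is a full subquiver. A rigid potential on an oriented cycle must contain that cycle, since otherwise the Jacobian ideal consists of longer paths. So every face occurs in $W''$, and has degree~$1$. By Lemma~\ref{lem:faces}, the grading differs from that of $Q(w')$ by a coboundary. Applying powers of $\Se_2$ to the summands changes the grading by an arbitrary coboundary, so we can make the two gradings equal. Uniqueness follows because the quiver is connected.

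By Lemma~\ref{lem:faces} again, $W''$ is now a combination of the faces with nonzero coefficients. Rescale the arrows and apply~(C3).
\end{proof}

\section{Curves from exceptional objects}\label{sec:curves}

We keep the standard word $w$, and put $\Sigma=\Sigma(w)$. Since the $V_v$ form a basis of homology, there are a Liouville form and an orientable line field on $\Sigma$ for which they are exact and gradable. Let $\cW$ be the derived partially wrapped Fukaya category of~$\Sigma$, with one stop on each boundary component. It has finite-dimensional graded morphism spaces $\Hom^*$, and it agrees with the topological Fukaya category of~\cite{HKK}; see~\cite{LP}. We need the following facts.

\begin{itemize}
\item[(F1)] Graded arcs, and graded simple closed curves with local systems of rank one, are objects of~$\cW$. Isomorphic objects have isotopic supports, where isotopies of arcs avoid the stops. Let $Z$ be a simple closed curve, and $Z'$ an embedded arc or a simple closed curve not isotopic to~$Z$. Then the dimension of $\Hom^*(Z,Z')$ is the geometric intersection number, and its Euler characteristic is the algebraic one, up to a sign convention \cite{HKK,Se1}.
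\item[(F2)] Every indecomposable object is an immersed arc or an immersed closed curve with a local system \cite[Theorem~4.3]{HKK}. Self-intersections and higher rank contribute endomorphisms \cite{OPS,AS}. Consequently, an object generated by closed curves whose graded endomorphism space is $\CC\oplus\CC[-1]$ is a simple closed curve with a local system of rank one.
\item[(F3)] For such an object $Z$, the twist $\mathsf T_Z(Z')=\Cone(\Hom^*(Z,Z')\otimes Z\to Z')$ acts on supports as the Dehn twist along the support of~$Z$ \cite{Se1}.
\item[(F4)] Let $\mathcal A$ be the directed $A_\infty$-category of $V_1,\dots,V_\mu$. Its products count immersed convex polygons~\cite{Se1}. For the tautological functor $\partial\colon D^b\mathcal A\to\cW$, there is a long exact sequence
\[
\cdots\to\Hom^j(X,Y)\to\Hom^j(\partial X,\partial Y)\to\Hom^{1-j}(Y,X)^\vee\to\cdots.
\]
Indeed, by Poincar\'e duality the quotient of the full subcategory on the $V_v$ by $\mathcal A$ is the bimodule $\mathcal A^\vee[-1]$; see~\cite{Se2}.
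\end{itemize}

\begin{lemma}\label{lem:directed}
For suitable gradings of the curves, there is an equivalence $D^b\mathcal A\simeq\cD$ which takes $V_v$ to~$E_v$.
\end{lemma}

\begin{proof}
Grade the curves compatibly with their orientations. By \eqref{eq:resolution} and (F3), an arrow $\alpha\colon u\to v$ gives a morphism $V_u\to V_v$ of odd degree, say $1-2d(\alpha)$. An immersed polygon cannot cover a region that meets $\partial\Sigma$. So the only immersed polygons are those of the faces. Their sides are coherently oriented, so they contribute to products of the odd morphisms at their corners. For a polygon with $r$ corners, the degrees of these morphisms add up to $r-2$. Thus $d$ sums to~$1$ on each face. By Lemma~\ref{lem:faces}, after even shifts of the curves, $d(\alpha)$ is the degree of~$\alpha$.

Now $\mathcal A$ has a generator of degree~$1$ for each arrow of degree~$0$, and a generator of degree~$2$ opposite to each arrow $\rho$ of degree~$1$. The only nontrivial products send the rest of a face through $\rho$ to this last generator, up to sign. Hence the Koszul dual of $\mathcal A$ is~$\widetilde\Lambda$, up to rescaling. Koszul duality for directed categories and Lemma~\ref{lem:potential} give the claim.
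\end{proof}

We regard $\partial$ as a functor $\cD\to\cW$. Recall that $X$ is \emph{exceptional} if $\Hom^*(X,X)=\CC$. A \emph{full exceptional collection} is a generating sequence $(X_1,\dots,X_\mu)$ of exceptional objects with $\Hom^*(X_v,X_u)=0$ for $u<v$. An example is $(E_1,\dots,E_\mu)$. The braid group acts on such collections by $(X,Y)\mapsto(\mathsf L_XY,X)$, where $\mathsf L_XY=\Cone(\Hom^*(X,Y)\otimes X\to Y)$.

\begin{definition}
If $X\in\cD$ is exceptional, then by (F4) and (F2) the object $\partial X$ is supported on a simple closed curve. We denote its isotopy class by~$|X|$.
\end{definition}

The point of the next proposition is that it applies to every full exceptional collection, whether or not it is known to lie in the braid orbit of $(E_v)$.

\begin{proposition}\label{pr:curves}
Let $(X_1,\dots,X_\mu)$ be a full exceptional collection in~$\cD$.
\begin{enumerate}
\item The curves $|X_v|$ form a basis of $H_1(\Sigma)$.
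\item For $u<v$, the geometric intersection number of $|X_u|$ and $|X_v|$ is $\dim\Hom^*(X_u,X_v)$.
\item The map $(X_v)\mapsto(|X_v|)$ is equivariant for the braid group.
\item The product $\tau_{|X_1|}\cdots\tau_{|X_\mu|}$ is isotopic to $\varphi$ relative to the boundary.
\item We have $|\Se X_v|=\varphi(|X_v|)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (F1), Euler characteristics of morphisms to arcs define a homomorphism $K_0(\cD)\to H_1(\Sigma)$ which takes an exceptional object to the class of its curve. It takes the basis $(E_v)$ to the basis $(V_v)$. This gives~(1). By (F4),
\begin{equation}\label{eq:ff}
\partial\colon\Hom^*(X,Y)\xrightarrow{\ \sim\ }\Hom^*(\partial X,\partial Y)\qquad\text{whenever }\Hom^*(Y,X)=0.
\end{equation}
Together with (F1) and (F3), this gives (2) and~(3).

For (4), we use a standard description of a composition of twists, cf.~\cite{Se1}. Fix $Z\in\cW$, and put $Z_m=\mathsf T_{\partial X_{m+1}}\cdots\mathsf T_{\partial X_\mu}(Z)$. We construct objects $Y_m\in\langle X_{m+1},\dots,X_\mu\rangle$ and morphisms $e_m\colon\partial Y_m\to Z$ with cone~$Z_m$, such that the induced map
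\[
\Hom^*(X_j,Y_m)\to\Hom^*(\partial X_j,Z)
\]
is an isomorphism for $j>m$. Start with $Y_\mu=0$. Given $Y_m$, let $M=\Hom^*(\partial X_m,Z_m)$. By~\eqref{eq:ff}, the composition $M\otimes\partial X_m\to Z_m\to\partial Y_m[1]$ comes from a morphism $M\otimes X_m\to Y_m[1]$. Let $Y_{m-1}$ be its cocone. The octahedral axiom extends $e_m$ to a morphism $e_{m-1}$ with cone $Z_{m-1}$. The required isomorphism holds for $j=m$ by the five lemma. It holds for $j>m$ because $\Hom^*(X_j,X_m)=0$.

The pair $(Y_0,e_0)$ represents the functor $X\mapsto\Hom(\partial X,Z)$. So $Z_0$ does not depend on the collection. By (F1) and (F3), the product in (4) therefore acts on all arcs in the same way as~$\varphi$. A mapping class relative to the boundary is determined by this action.

For (5), move $X_v$ to the last position without changing it. Then $\Se X_\mu$ is a shift of $\mathsf L_{X_1}\cdots\mathsf L_{X_{\mu-1}}X_\mu$, and we apply (3) and~(4).
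\end{proof}

\section{From mutations to homeomorphisms}\label{sec:forward}

In this section, $w$ and $w'$ are arbitrary standard words.

\begin{proposition}\label{pr:homeo}
For every triangle equivalence $F\colon\cD(w')\to\cD(w)$, there is a homeomorphism $h_F\colon\Sigma(w')\to\Sigma(w)$, unique up to isotopy, with $h_F(V'_v)=|FE'_v|$ for all~$v$. It conjugates $\varphi'$ to $\varphi$ relative to the boundary.
\end{proposition}

\begin{proof}
The functor $F$ commutes with the braid action and preserves dimensions of morphism spaces. So the tuples $(|FE'_v|)$ and $\bV(w')$ are similar, by parts (1)--(3) of Proposition~\ref{pr:curves}. Theorem~\ref{th:rigid} gives an embedding~$h_F$. By part~(1) and Lemma~\ref{lem:embedding}, we may take it to be a homeomorphism. It is unique by Lemma~\ref{lem:unique}, and it conjugates the monodromies by part~(4).
\end{proof}

\begin{proposition}\label{pr:faithful}
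If $h_F$ and $h_G$ are isotopic, then there is an integer $j$ such that $GE'_v\cong FE'_v[j]$ and $GP'_v\cong FP'_v[j]$ for all~$v$.
\end{proposition}

\begin{proof}
Put $X_v=FE'_v$ and $Y_v=GE'_v$, so that $|X_v|=|Y_v|$. Let $m=(a,b)$ be a brick of~$w'$. The arc across the band $b$ meets $V'_m$ once and misses $V'_v$ for all $v<m$. Let $c_m$ be its image under~$h_F$.

We show by descending induction on $m$ that $\langle X_1,\dots,X_m\rangle=\langle Y_1,\dots,Y_m\rangle$. This is true for $m=\mu$. Suppose that it holds for~$m$, and call this category $\cD_m$. Every $X\in\cD_m$ fits into a triangle $M\otimes X_m\to X\to X'$, with $M$ a graded vector space and $X'\in\langle X_1,\dots,X_{m-1}\rangle$. By (F1), we have $\dim\Hom^*(\partial X,c_m)=\dim M$. Therefore
\[
\langle X_1,\dots,X_{m-1}\rangle=\{X\in\cD_m:\ \Hom^*(\partial X,c_m)=0\}.
\]
The same holds for the $Y_v$, which completes the induction.

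Both $X_m$ and $Y_m$ generate the left orthogonal of $\cD_{m-1}$ in $\cD_m$. So $Y_m\cong X_m[j_m]$ for some integer~$j_m$. For $u<v$ joined by an arrow, the spaces $\Hom^*(X_u,X_v)$ and $\Hom^*(Y_u,Y_v)$ are one-dimensional and lie in the same degree. As the quiver is connected, all $j_m$ are equal. Finally, the $P'_v$ and the $E'_v$ are dual exceptional collections, so each determines the other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:injection}]
Given $g$, choose $F$ as in Proposition~\ref{pr:lift}, and put $\Theta(g)=[h_F]$. The objects $FP'_v$, and hence the $FE'_v$, are determined by $g$ up to a common power of~$\Se_2$. By Proposition~\ref{pr:curves}(5), composing $F$ with $\Se_2$ composes $h_F$ with~$\varphi$. So $\Theta(g)$ is well defined, by Lemma~\ref{lem:openbook}. The shift does not change curves, so $\Theta$ is invariant under $\DT$.

Suppose that $\Theta(g_1)=\Theta(g_2)$. By Lemma~\ref{lem:openbook}, we can choose the two equivalences so that their homeomorphisms are isotopic. By Proposition~\ref{pr:faithful} and (C1), the elements $g_1$ and $g_2$ then differ by a power of~$\DT$.
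\end{proof}

\section{From homeomorphisms to mutations}\label{sec:backward}

\begin{proposition}\label{pr:compatible}
Suppose that a sequence of moves leads from a standard word $w$ to a standard word~$w'$. Let $g$ be the resulting mutation equivalence, and let $h\colon\Sigma(w')\to\Sigma(w)$ be the homeomorphism given by Lemma~\ref{lem:moves}. Then $\Theta(g)=[h]$.
\end{proposition}

\begin{proof}
Recall from~\cite{KY} that a \emph{silting} object $T$, that is, a generator with no self-extensions of positive degree, defines a $t$-structure. Its heart is the module category of $\operatorname{End}(T)$, and its simple objects $X_v$ are dual to the summands~$T_v$. We carry along the sequence of mutations a lift $T\in\cD(w)$ of the current seed such that
\begin{itemize}
\item[(a)] the arrows going down one row have degree~$1$, and all others have degree~$0$;
\item[(b)] $T$ is silting;
\item[(c)] the $X_v$, suitably ordered, form a full exceptional collection whose curves are the current tuple of Lemma~\ref{lem:moves}.
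\end{itemize}
We start with $T=\Lambda$. Consider a mutation at $k$ coming from (M2) or (M3). The arrows leaving $k$ do not go down, so they have degree~$0$, and we mutate $T$ as in~(C2).

The rules for degrees in (C2) preserve~(a). For (M3) this is immediate, since the arrows leaving $k$ are horizontal and those entering it are oblique. For (M2), let $l,r$ be the left and right neighbors of $k$ in row~$i$, and $l',r'$ its left and right neighbors in row $i+1$. Some of these may be absent. The arrows $l\to k$, $k\to r$ and $k\to l'$ have degree~$0$, and $r'\to k$ has degree~$1$. The new arrows of degree~$1$ are $k\to l$, $r'\to r$ and $r'\to l'$. The last one cancels against $l'\to r'$. Since $k$ passes to row $i+1$, condition (a) holds.

The new object is a silting mutation of~$T$, so (b) is preserved~\cite{KY}. The arrows of $\operatorname{End}(T)$ are the arrows of degree~$0$. So $\Hom^1(X_k,X_j)\ne0$ exactly when $j$ is the head of an arrow leaving~$k$. For such $j$ the whole space $\Hom^*(X_k,X_j)$ is one-dimensional, by Lemma~\ref{lem:moves} and Proposition~\ref{pr:curves}(2). By the mutation rule for simple objects~\cite{KY}, these $X_j$ are replaced by $\mathsf L_{X_k}X_j$, the object $X_k$ is shifted, and the others are unchanged. The remaining curves passed in the slide are disjoint from $|X_k|$, so their objects are orthogonal to~$X_k$. Thus the new collection is obtained by the braid of the slide, and (c) follows from Proposition~\ref{pr:curves}(3).

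The inverse of (M2) is treated dually, using that the arrows entering $k$ have degree~$0$. At the end, (a) says that $T$ is the lift of Proposition~\ref{pr:lift}. So $FE'_v\cong X_v$, and $h_F$ is isotopic to $h$ by~(c).
\end{proof}

From now on, $w$ and $w'$ come from singularities, with links $L,L'$ and braid axes $A,A'$. The next lemma is the only place where this is used. It is a consequence of the classical theory of graph manifolds.

\begin{lemma}\label{lem:axis}
Every element of $\Top(L',L)$ has a representative which takes $A'$ to~$A$, preserving orientation.
\end{lemma}

\begin{proof}
The exterior of $L$ is the graph manifold described by the dual graph of the minimal embedded resolution. Each vertex contributes a circle bundle, whose fibers we orient so that they link $L$ positively. The pieces of the JSJ decomposition correspond to the vertices of valence at least~$3$, where branches count towards the valence. Each piece has a unique Seifert fibration up to isotopy~\cite{EN}. So a given homeomorphism can be isotoped to respect the pieces and their fibrations.

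The other vertices form chains, with self-intersections at most~$-2$. Each chain occupies a thickened torus with a distinguished slope at either end. This slope is the fiber of a piece, a meridian of~$L$, or the meridian of a solid torus. The fibers over the vertices of the chain are recovered from the two slopes by the Hirzebruch--Jung continued fraction \cite{Ne,PP}. Hence the homeomorphism induces an isomorphism of weighted dual graphs. It takes the fiber over each vertex to the fiber over its image, up to isotopy in the exterior.

The curve of the first blow-up is the only one with coefficient~$1$ in the relative canonical divisor. These coefficients are determined by the weighted graph, so this vertex is preserved. The fiber over it is the link of a line not tangent to the curve, that is, the axis.
\end{proof}

\begin{proposition}\label{pr:onto}
Every element of $\Top(L',L)$ is defined by a sequence of moves from $w$ to~$w'$.
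\end{proposition}

\begin{proof}
Choose a representative $H$ as in Lemma~\ref{lem:axis}. Then the braids $\beta,\beta'$ of $w,w'$ have the same number $n$ of strands. The group of $L\cup A$ is $F_n\rtimes_\beta\ZZ$. Here the free group $F_n$ of the punctured disk is the kernel of the linking number with~$A$. So $H$ induces an outer automorphism of~$F_n$. It permutes the conjugacy classes of the standard generators and fixes that of their product. By Artin's theorem it is given by a braid~$z$, and $\beta'=z^{-1}\beta z$ modulo the center of the braid group. Both braids have length $\mu+n-1$, so the equality is exact. Multiplying $z$ by a power of $\Delta^2$ does not change the outer automorphism, so we may assume that $z$ is positive.

We finish with Garside's argument, as in S.~Orevkov's observation \cite[Lemma~13.4]{FPST}. Let $z=z_1\cdots z_m$ be the left normal form, so that each $z_j$ divides~$\Delta$. Since $\beta$ and $\beta'$ are divisible by $\Delta^2$, so is each intermediate conjugate $\beta_j=(z_1\cdots z_j)^{-1}\beta\,z_1\cdots z_j$ \cite[Theorem~4.1]{EM}. Thus $z_{j+1}$ divides $\beta_j$ on the left. So we can pass from $\beta_j$ to $\beta_{j+1}$ by rewriting it to begin with $z_{j+1}$ and shifting these letters to the end.

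The homeomorphism defined by all these moves induces the outer automorphism $z$ of~$F_n$. The group $F_n$ maps onto the group of the link. By Waldhausen's theorem, this homeomorphism is isotopic to~$H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The map $\Theta$ is injective by Theorem~\ref{th:injection}. It has the stated effect on sequences of moves by Proposition~\ref{pr:compatible}, and is therefore surjective by Proposition~\ref{pr:onto}. It follows that every mutation equivalence is defined by a sequence of moves, up to a power of~$\DT$. Concatenating such sequences composes both the mutation equivalences and the homeomorphisms. Hence $\Theta$ is compatible with composition.
\end{proof}

\section{Grassmannians and other examples}\label{sec:examples}

It remains to find the order of $\DT$.

\begin{lemma}\label{lem:order}
For a standard word, $\DT^j=1$ if and only if there is an integer $m$ with $P_v[j]\cong\Se_2^mP_v$ for all~$v$. In that case $\varphi^m$ is isotopic to the identity. In particular, if $\varphi$ has infinite order, then so does $\DT$.
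\end{lemma}

\begin{proof}
The first claim follows from (C1) and the uniqueness in Proposition~\ref{pr:lift}. The second follows from Proposition~\ref{pr:curves}(5) and Lemma~\ref{lem:unique}. If $\varphi$ has infinite order, then $m=0$, and hence $j=0$.
\end{proof}

The singularity $x^a+y^b=0$ with $a\ge b\ge3$ has the standard word $(\sigma_{b-1}\cdots\sigma_1)^a$. Its quiver is the mutable part of the quiver of $\Gr_{a,a+b}$; cf.\ \cite[Remark~16.2]{FPST}.

\begin{corollary}\label{cor:grassmannian}
Let $a\ge b\ge3$ and $d=\gcd(a,b)$. The cluster modular group $\Gamma$ of $\Gr_{a,a+b}$ is a central extension
\[
1\to\ZZ/N\ZZ\to\Gamma\to M\to1,\qquad N=2(a+b)/d,
\]
whose kernel is generated by $\DT$. Here $M$ is the mapping class group of a sphere with $d$ punctures, which may be permuted, and with $e$ further marked points, each of which is fixed. We have $e=0$ if $a=b$; $e=1$ if $b$ is a proper divisor of~$a$; and $e=2$ otherwise. In particular, if $d=1$, then $\Gamma$ is cyclic of order $2(a+b)$.
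\end{corollary}

For $e=1$, the group $M$ is the braid group on $d$ strands modulo its center. For $e=2$, it is the extended affine braid group modulo its center.

\begin{proof}
The link consists of $d$ regular fibers of the Seifert fibration of $S^3$ with weights $a/d$ and~$b/d$. This fibration has $e$ exceptional fibers, of different orders. Every symmetry of the link is isotopic to one preserving the fibration, which gives a homomorphism $\Sym(L)\to M$. It is onto, since an isotopy of the base fixing the $e$ marked points lifts to~$S^3$. An element of the kernel is a product of twists along vertical annuli joining different boundary tori \cite[\S25]{Jo}. The base is planar, so such a product preserves the meridians only if it is trivial. Hence $\Sym(L)\cong M$, and Theorem~\ref{th:main} applies.

The algebra $\Lambda$ is the tensor product of the path algebras of the linear quivers $A_{a-1}$ and $A_{b-1}$. Their Serre functors satisfy $\Se^a\cong[a-2]$ and $\Se^b\cong[b-2]$, respectively. So $\Se_2^{ab/d}\cong[-N]$ on~$\cD$. The monodromy has order $ab/d$. By Lemma~\ref{lem:order}, the order of $\DT$ is~$N$.
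\end{proof}

\begin{example}
For $(a,b)=(3,3)$, $(4,3)$ and $(5,3)$, the group has order $24$, $14$ and~$16$. These are the known orders in types $D_4$, $E_6$ and $E_8$~\cite{ASS}. For $(6,3)$ we get an extension of $\mathrm{PSL}_2(\ZZ)$ by $\ZZ/6\ZZ$. For $\Gr_{3,10}$, which has infinite mutation type, the group is $\ZZ/20\ZZ$.
\end{example}

\begin{example}
The singularity $y=x^{3/2}+x^{7/4}$ is not quasihomogeneous. Its knot is the $(2,13)$-cable of the trefoil. The exterior consists of two Seifert pieces, each fibered over a sphere with three distinguishable cone points or holes. So $\Sym(L)$ is generated by twists along the torus between the pieces, and a twist in the direction of either fibration is trivial. The two fibers have slopes $6$ and $13/2$, so they generate the homology of this torus. Hence $\Sym(L)$ is trivial. The exterior is not Seifert fibered, so the monodromy has infinite order. By Theorem~\ref{th:main} and Lemma~\ref{lem:order}, the cluster modular group is infinite cyclic, generated by~$\DT$.
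\end{example}

\end{document}
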